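\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{\bf Linear Confinement at Every Coupling in Hamiltonian Compact QED$_{2+1}$, up to Temperatures of Order $g^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Compact quantum electrodynamics in two space dimensions is a basic model of confinement. Its Kogut--Susskind Hamiltonian has been expected since the 1970s to bind static charges by a linear potential at every coupling $g$. The known proofs at weak coupling concern Euclidean models with a fixed time step. We prove the prediction for the Hamiltonian, both in the ground state and at all temperatures $T\le cg^2$. Uniformly in the volume, the free energy of any neutral configuration of integer charges is at least $cg^2e^{-C/g^2}$ times its optimal transport cost. The proof has two steps. A correlation inequality reduces the continuous-time paths to block averages, joined by trees of latent Gaussian variables. An explicit recursion then shows that each tree amplifies an exponentially weak preference for integer values until a Peierls argument applies. Converse bounds show that the ground state string tension is $\exp\{-\Theta(g^{-2})\}$ as $g\to0$, and that the deconfinement temperature is of order $g^2$ for all $g$. The confinement bound extends to the gauge group $U(N)$.
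\end{abstract}

\section{Introduction}

The Hamiltonian of Kogut and Susskind \cite{KS} is the standard description of a lattice gauge field in continuous time. Its $U(1)$ version on the square lattice is a test case for variational methods \cite{DQSW}, Monte Carlo methods \cite{Loan} and quantum simulation \cite{Alc}. Polyakov \cite{Pol77} argued that monopoles make this theory confine at every coupling $g$, with a string tension exponentially small in $1/g^2$. See \cite{BMK} for the lattice argument and \cite{DQSW} for its Hamiltonian form. Confinement is also predicted to survive heating, up to a temperature of order $g^2$ \cite{Parga,SY,AZ}. These predictions are hard to test at weak coupling, where finite-size effects can hide the tension \cite{Negro}.

The rigorous theory is mostly Euclidean. Glimm and Jaffe \cite{GJ} proved a logarithmic lower bound on the potential. Fr\"ohlich \cite{Fro} transferred it to $U(N)$, and Chatterjee \cite{Cha} gave a short proof. G\"opfert and Mack \cite{GM} proved a linear bound at all couplings for the Villain action, and Tomar \cite{Tom} recently obtained the area law for the Wilson action. These are the closest results to ours. They concern zero temperature and a fixed time step. The Hamiltonian appears only when the time step tends to zero, so that one Euclidean coupling diverges and the other vanishes. Comparison with an isotropic model is lost in this limit. Positive temperature is a further obstacle, because the system becomes two-dimensional at large distances and an isolated monopole no longer has finite action. To our knowledge, a linear potential for the Hamiltonian was previously established only at strong coupling.

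We work with the dual description by integer heights that jump at Poisson times. The electric energy is a quadratic form in the heights, and lowering this form can only lower the free energy of charges. This is a continuous-time version of the inequalities of Ginibre \cite{Gin}, Fr\"ohlich and Park \cite{FP}, Messager, Miracle-Sol\'e and Pfister \cite{MMP}, and Regev and Stephens-Davidowitz \cite{RSD}. We lower the form until the system consists of small independent blocks, which interact only through their averages and a hierarchy of latent Gaussian variables. Hierarchical Coulomb gases have long been studied as approximations \cite{MP}. Here the hierarchy is embedded in the original lattice and gives a rigorous bound. No cluster expansion is needed, and the magnetic coupling affects only the size of the blocks and the depth and leaf couplings of the hierarchy.

Section~\ref{method} defines the model and the latent variables. Section~\ref{theory} states the confinement theorem, Section~\ref{sharp} the converse bounds, and Section~\ref{ext} the extension to $U(N)$. All proofs are in the supplement.

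\section{Method: latent Gaussian trees}\label{method}

Let $\Lambda\subset\Z^2$ be a finite rectangle, with oriented edges $\cE$ and plaquettes $\cP$. Let $\partial:\R^\cP\to\R^\cE$ send a plaquette to its counterclockwise boundary. Thus $(\partial h)_e$ is the difference of $h$ across $e$, with $h=0$ outside $\Lambda$. We write $\dv$ for the outflow at a vertex and $|\cdot|$ for the Euclidean norm. The letters $c,C$ denote positive absolute constants.

On $L^2((\R/2\pi\Z)^\cE)$, put $E_e=-i\,d/d\theta_e$ and $B=\partial^\top\theta$. For $a,\lambda>0$ let
\begin{equation}\label{H}
H=\frac a2\sum_{e\in\cE}E_e^2+\lambda\sum_{p\in\cP}(1-\cos B_p),
\qquad \nu=\sqrt{\lambda/a}.
\end{equation}
The usual normalization is $a=g^2$ and $\lambda=g^{-2}$, so that $\nu=g^{-2}$. Static charges $\rho\in\Z^\Lambda$ select the invariant subspace $\dv E=\rho$. Writing $\Tr_\rho$ for the trace over this subspace, their free energy at inverse temperature $\beta$ is
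\[
V_\beta(\rho)=-\frac1\beta\log\frac{\Tr_\rho e^{-\beta H}}{\Tr_0e^{-\beta H}} .
\]
The limit $V_\infty(\rho)$ is the difference between the ground state energies of the two subspaces. The transport cost of $\rho$ is
\[
\|\rho\|=\min\Big\{\sum_e|\eta_e|:\ \eta\text{ an integer flow on }\Z^2,\ \dv\eta=\rho\Big\}.
\]
For charges $\pm q$ at lattice distance $R$, it equals $qR$.

Fix $\eta\in\Z^\cE$ with $\dv\eta=\rho$. Every integer field with this divergence is $\eta+\partial h$ for a unique $h\in\Z^\cP$, and $e^{\pm iB_p}$ changes $h_p$ by $\pm1$. With $\kappa=\lambda/2$, the Dyson series gives $\Tr_\rho e^{-\beta H}=e^{-\beta\lambda|\cP|}Z(\eta)$, where
\begin{equation}\label{Z}
Z(s)=\int\kappa^{\#h}\,\mathbb I\{h(\beta)=h(0)\}
\exp\Big\{-\frac a2\int_0^\beta|s+\partial h(t)|^2dt\Big\}\,dh,\qquad s\in\R^\cE .
\end{equation}
Each $h_p$ is an integer step function with jumps $\pm1$, and $\#h$ is the total number of jumps. The measure $dh$ is counting measure on the initial values and the signs of the jumps, and Lebesgue measure on the ordered jump times of each $h_p$.

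\subsection{Reduction to block averages}

Set $K=10^8$ and suppose $K\le\beta a<\infty$. Divide $[0,\beta]$ into $n=\lfloor\beta a/K\rfloor$ \emph{slabs} of length $b=\beta/n$, so that $K\le ab\le2K$. Define
\begin{equation}\label{par}
r=\lceil b\sqrt{a\lambda}\,\rceil,\qquad
\zeta=\tfrac14e^{-600\nu},\qquad
D=1+\lceil\log_{3/2}(200/\zeta^2)\rceil,\qquad
\ell=2^{D+1}r .
\end{equation}
Since $r\le1+2K\nu$, we have $\ell\le Ce^{C\nu}$.

Suppose for now that $\Lambda$ is tiled by \emph{cells} of $\ell\times\ell$ plaquettes. In each cell, with coordinates measured from its lower left corner, take the disjoint squares
\[
\big[i2^jr,(i+1)2^jr\big)\times\big[(2^j-1)r,(2^{j+1}-1)r\big),
\qquad 0\le j\le D,\quad 0\le i<2^{D-j}.
\]
A square of level $j\ge1$ rests on two squares of level $j-1$, its children. This defines a binary tree. Its leaves have side $r$ and its root has side $\ell/2$.

For a leaf $S$ and a slab, let $y_S$ be the average of $h$ over both. Let $\nabla_Sh$ be the vector of differences of $h$ across edges interior to $S$. The \emph{leaf measure} is the probability measure proportional to
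\begin{equation}\label{leaf}
\kappa^{\#h}\exp\Big\{-\frac a8\int_0^b|\nabla_Sh|^2dt\Big\}dh
\end{equation}
on paths $(h_p)_{p\in S}$ with free endpoints, taken modulo a common integer shift. Under this measure $y_S$ is well defined modulo one.

\subsection{The hierarchical model}

The cells are the plaquettes of a coarse lattice, whose boundary map we also call $\partial$. Suppose that $\rho\ne0$ is supported on the corners of cells. Choose an integer coarse flow $m$ with divergence $\rho$. Let $\eta$ equal $m_e$ along each side $e$ of a cell, and zero elsewhere.

In each slab, attach a latent variable $\psi_S\in\R$ to every square that is not a leaf, and put $\psi_S=y_S$ at the leaves. Let $\Psi$ be the vector of root variables, and let $S^+$ be the parent of $S$. For $s\in\R$ define
\begin{equation}\label{A}
A(y,\psi,s)=\sum_{S\text{ not a root}}K_S(\psi_S-\psi_{S^+})^2+20\,|sm+\partial\Psi|^2 .
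\end{equation}
Here $K_S=2\pi^2/\log(1/\zeta)\le15$ if $S$ is a leaf, and $K_S=10^5$ otherwise. The hierarchical model has independent slabs and the quadratic form
\begin{equation}\label{Q}
Q_*(h,s)=\sum_{\text{slabs}}\Big[\frac a4\sum_{\text{leaves }S}\int|\nabla_Sh|^2dt
+\min_\psi A(y,\psi,s)+\varepsilon\sum_{p\text{ in no leaf}}\int h_p^2\,dt\Big].
\end{equation}
The term with $\varepsilon>0$ only makes the unused paths integrable. They contribute a factor that does not depend on $s$.

Gaussian integration shows that $e^{-\min A/2}$ is a constant multiple of $\int e^{-A/2}d\psi$. We may therefore integrate out the leaves first, and then each level of each tree. Up to a factor independent of $m$, the partition function of one slab at $s=1$ is
\begin{equation}\label{root}
\mathcal Z(m)=\int e^{-10|m+\partial\Psi|^2}\prod_{\text{cells }X}f(2\pi\Psi_X)\,d\Psi ,
\end{equation}
where $f$ is a positive, even, $2\pi$-periodic function. The depth $D$ is chosen so that $f$ is sharply peaked at zero, however large $\lambda$ is.

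\section{Theoretical results: linear confinement}\label{theory}

We use two conditions. Neither restricts the magnetic coupling.
\begin{enumerate}[label=(C\arabic*)]
\item The charges are integers and $\sum_x\rho_x=0$.
\item The inverse temperature satisfies $10^8/a\le\beta\le\infty$.
\end{enumerate}

\begin{theorem}\label{t1}
There are absolute constants $c,C>0$ such that, for all $a,\lambda>0$ and all rectangles $\Lambda$, conditions (C1) and (C2) imply
\[
V_\beta(\rho)\ \ge\ c\,a\,e^{-C\nu}\,\|\rho\| .
\]
In particular, for every $g>0$ and every temperature $0\le T\le10^{-8}g^2$, charges $\pm q$ at distance $R$ have free energy at least $cg^2e^{-C/g^2}qR$.
\end{theorem}

Condition (C1) is needed for the charged subspace to be nonzero. The bound has no additive correction, and it covers any number of charges. It also shows that the tension of a string grows at least linearly with the flux it carries.

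\section{Sharpness of the tension and the temperature range}\label{sharp}

The free energy decreases as $\Lambda$ grows (Lemma~\ref{basic}). We can therefore define the string tension
\[
\sigma(\beta)=\liminf_{R\to\infty}\frac1R\lim_{\Lambda\uparrow\Z^2}V_\beta(\delta_{(0,0)}-\delta_{(R,0)})
\]
and the deconfinement temperature $T_c=\sup\{1/\beta:\sigma(\beta)>0\}$.

\begin{theorem}\label{t2}
For all $a,\lambda>0$,
\[
c\,a\,e^{-C\nu}\le\sigma(\infty)\le C\,a\,e^{-\nu/4},
\qquad\qquad c\,a\le T_c\le C\,a .
\]
\end{theorem}

Thus the tension becomes exponentially small at weak coupling, while $T_c/g^2$ stays between two absolute constants. Both lower bounds come from Theorem~\ref{t1}. The upper bound on the tension uses a trial state in the spirit of \cite{DQSW}. The upper bound on $T_c$ follows the classical comparison with a spin model \cite{Pol78,Sus}. It uses the theorem of Fr\"ohlich and Spencer \cite{FS}, which is stated in the proof.

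\section{Extension to the gauge group $U(N)$}\label{ext}

On $L^2(U(N)^\cE)$ consider
\[
H_N=-\frac a2\sum_e\Delta_e+\lambda\sum_p(N-\operatorname{Re}\tr U_p).
\]
Here $\Delta$ is the Laplacian of the inner product $-\tr(XY)$, and $U_p$ is the holonomy around $p$. Static sources are irreducible representations $\pi_x$ of $U(N)$, with characters $\chi_x$. Their central charges $\rho_x\in\Z$ are defined by $\pi_x(e^{i\theta}I)=e^{i\rho_x\theta}I$. If $\mathcal U(\gamma)$ is the gauge transformation by $\gamma\in U(N)^\Lambda$, the partition function with sources is
\[
Z_N(\pi)=\int\prod_x\overline{\chi_x(\gamma_x)}\ \Tr\big(\mathcal U(\gamma)e^{-\beta H_N}\big)\,d\gamma .
\]
We write $Z_N(\mathbf 1)$ when all the representations are trivial.

\begin{theorem}\label{t3}
If the central charges satisfy (C1) and $10^8N/a\le\beta<\infty$, then
\[
\frac{Z_N(\pi)}{Z_N(\mathbf 1)}\le\Big(\prod_x\dim\pi_x\Big)
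\exp\Big\{-\beta\,\frac{c\,a}{N}\,e^{-CN\nu}\|\rho\|\Big\}.
\]
\end{theorem}

Letting $\beta\to\infty$ removes the dimension factor. A quark and an antiquark therefore have a ground state energy that grows at least linearly with their distance, for every $N$ and every coupling.

\section{Discussion}

The proof separates the roles of the two couplings. The product $\beta a$ determines whether a tree amplifies a periodic signal. The ratio $\lambda/a$ determines how weak the signal is at the leaves, and hence how deep the tree must be. This explains why $T_c$ is so much larger than the tension would suggest.

Our constants are far from optimal. We do not determine the limits of $g^2\log\sigma(\infty)$ or $T_c/g^2$, or the nature of the transition, and we do not prove a spectral gap. Theorem~\ref{t3} relies on the central circle of $U(N)$ and says nothing about $SU(N)$.

\section*{Supplement}
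\subsection*{Appendix: Proofs}

The proofs rest on two definitions and six lemmas.

\begin{definition}\label{d1}
Path systems. Consider finitely many paths, each on a bounded time interval, with the measure $dh$ of Section~\ref{method}. Let $\mathcal X$ be the vector space of pairs $(h,s)$, where $h$ is a family of real step functions and the source $s$ lies in a real vector space. Let $Q$ be a nonnegative quadratic form on a subspace of $\mathcal X$, extended by $+\infty$. Let $G$ be a positive definite function on $\mathcal X$. Let $z_p(t)$ be complex amplitudes with $|z_p(t)|\le\kappa$, and let $z(h)$ be the product of $z$ over the upward jumps and $\bar z$ over the downward jumps. All of these are assumed measurable in the jump times. Put
\[
Z(s)=\int\kappa^{\#h}e^{-Q(h,s)/2}dh,\qquad
Z'(s)=\int z(h)G(h,s)e^{-Q(h,s)/2}dh,
\]
and assume $0<Z(s)<\infty$ for all $s$. We write $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ for the normalized integrals at $s=0$.
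\end{definition}

Characters, indicators of subspaces, and functions $e^{-Q'}$ with $Q'$ a nonnegative quadratic form are positive definite. So are their products.

\begin{definition}\label{d2}
Peaked functions. For $J>0$, let $\mathcal C(J)$ be the set of smooth, positive, even, $2\pi$-periodic functions $u$ with $-u'(x)\ge Ju(x)\sin x$ on $[0,\pi]$.
\end{definition}

The first lemma applies the duplication method of \cite{Gin,MMP,RSD} to jump paths.

\begin{lemma}\label{rep}
The following hold in a path system.
\begin{enumerate}[label=(\alph*)]
\item $Z'(0)\ge0$ and $|Z'(s)|\le Z'(0)Z(s)/Z(0)$.
\item $Z(s)^2Z(s')^2\le Z(0)^2Z(s+s')Z(s-s')$. If $Z$ is bounded, then $Z(s)\le Z(0)$.
\item If $L$ is a real linear function of $h$ with $\langle L^2\rangle<\infty$, then $\langle\cos L\rangle\ge e^{-\langle L^2\rangle/2}$.
\item If also $z\equiv\kappa$, $G\ge0$ and $Z'(0)>0$, then $\langle L^2\rangle'\le\langle L^2\rangle$.
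\end{enumerate}
\end{lemma}

\begin{proof}
Write $Z'(s)Z(s')$ as an integral over $(h,h')$, and put $u=h'+h$ and $v=h'-h$. Off a null set, $h$ and $h'$ never jump together. Then $u$ and $v$ have the same set of jumps, all of size one, and their initial values have the same parities. Call these shared data the type. A jump of $h'$ gives equal signs in $u$ and $v$, and a jump of $h$ gives opposite signs. Hence $dh\,dh'$ becomes a measure on types, times counting measure on all pairs $(u,v)$ of the given type.

Put $X=(u,s'+s)$ and $Y=(v,s'-s)$. By the parallelogram law, the integrand is
\[
\mathcal K(X,Y)=e^{-Q(X)/4}e^{-Q(Y)/4}\,G\Big(\frac{X-Y}2\Big)\prod_{\text{jumps}}M(\Delta u,\Delta v),
\qquad M=\begin{pmatrix}\kappa&z\\ \bar z&\kappa\end{pmatrix},
\]
where $M$ is indexed by the signs $+,-$. For a fixed type, every factor is a positive semidefinite kernel. By the Schur product theorem, so is $\mathcal K$. Sum over $u,v$ and integrate over types. This converges absolutely because $|G|\le G(0)$. It follows that
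\[
(s_1,s_2)\longmapsto Z'\Big(\frac{s_1-s_2}2\Big)Z\Big(\frac{s_1+s_2}2\Big)
\]
is positive semidefinite. Thus $Z'(0)\ge0$ and
\[
|Z'(s)|^2Z(s')^2\le Z'(0)^2Z(s'+s)Z(s'-s).
\]
Since $Z$ is even, $s'=0$ gives (a), and $Z'=Z$ gives the first part of (b). In particular $(Z(s)/Z(0))^4\le Z(2s)/Z(0)$. Iterating this shows that $Z$ is unbounded if $Z(s)>Z(0)$.

For (c), take $Z'=Z$ and $s=s'=0$. Given the type, $u$ and $v$ are independent with the same symmetric law. Let $\phi$ be the conditional mean of $e^{iL(u)}$, which is real. The mean of $\phi$ is $\langle\cos L\rangle^2$. Since $u+v=2h'$, the mean of $\phi^2$ is $\langle\cos2L\rangle$. Hence $\langle\cos2L\rangle\ge\langle\cos L\rangle^4$, and so
\[
\langle\cos L\rangle\ge\langle\cos(2^{-j}L)\rangle^{4^j}\longrightarrow e^{-\langle L^2\rangle/2}.
\]
For (d), the integral of $L(u)L(v)\mathcal K$ is nonnegative, and $L(u)L(v)=L(h')^2-L(h)^2$.
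\end{proof}

\begin{lemma}\label{basic}
For $Z$ in \eqref{Z}, put $F(s)=-\beta^{-1}\log\{Z(s)/Z(0)\}$, so that $V_\beta(\dv\eta)=F(\eta)$ for integer $\eta$. Then
\[
\frac a{16}|\dv s|^2\le F(s)\le\frac a2|s|^2,\qquad F(s+s')\le2F(s)+2F(s').
\]
Moreover, $V_\beta(\rho)$ does not increase when $\Lambda$ is enlarged.
\end{lemma}

\begin{proof}
Fix the jumps of $h$. By Jensen's inequality in time, the sum over initial values is at most $\sup_w\sum_{k\in\Z^\cE}e^{-\beta a|k+w|^2/2}<\infty$. The jumps have finite total weight. So $Z$ is bounded, and Lemma~\ref{rep}(b) gives $F\ge0$ and the inequality for $F(s+s')$.

Write $s=s^\perp+\partial w$ with $s^\perp$ orthogonal to the range of $\partial$. Then $F(s)=\frac a2|s^\perp|^2+F(\partial w)$. Also $|\dv s|^2=|\dv s^\perp|^2\le8|s^\perp|^2$, which gives the lower bound. The upper bound follows from
\[
Z(s)/Z(0)=e^{-\beta a|s|^2/2}\Big\langle\cosh\Big(a\int_0^\beta s\cdot\partial h\,dt\Big)\Big\rangle .
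\]
For the last claim, apply Lemma~\ref{rep}(a) in the larger rectangle, with $G$ the indicator that $h$ vanishes on the new plaquettes.
\end{proof}

\begin{lemma}\label{dom}
In the setting of \eqref{Q}, if $\varepsilon>0$ is small enough, then for all real $(h,s)$,
\[
Q_*(h,s)\le a\int_0^\beta|s\eta+\partial h|^2dt .
\]
\end{lemma}

\begin{proof}
Let $R$ be a rectangle of plaquettes with sides at most $d$. Its Neumann Laplacian has spectral gap at least $4/d^2$. So for a function $w$ on $R$, and subsets $S,S'$ with at least $d^2/16$ elements each, the averages satisfy $(w_S-w_R)^2\le4|\nabla_Rw|^2$. Hence
\begin{equation}\label{poin}
(w_S-w_{S'})^2\le16|\nabla_Rw|^2 .
\end{equation}
Fix a slab, let $\bar h$ be the time average of $h$, and choose $\psi_S$ to be the average of $\bar h$ over $S$.

For a tree term of \eqref{A}, apply \eqref{poin} to $\bar h$ on the union of the parent and its two children. For a coarse edge $e$, let $X$ and $X'$ be the cells on its left and right. A cell outside $\Lambda$ carries $h=0$. Apply \eqref{poin} to $\bar h+sm_e\mathbb I_X$ on $X\cup X'$, with $S,S'$ the two roots. In both cases the differences on the right of \eqref{poin} are zero or, up to sign, entries of $s\eta+\partial\bar h$. Each edge is used by at most four tree terms and four coarse terms. Therefore
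\[
\min_\psi A\le128\cdot10^5\,|s\eta+\partial\bar h|^2
\le\frac{ab}4|s\eta+\partial\bar h|^2\le\frac a4\int_{\text{slab}}|s\eta+\partial h|^2dt .
\]
The leaves are disjoint and $\eta$ vanishes inside them, so the leaf terms use at most another quarter of the form. Finally, $\dv\eta\ne0$ makes $(h,s)\mapsto s\eta+\partial h$ injective on $\R^\cP\times\R$. The remaining half therefore dominates the last term of \eqref{Q} for small $\varepsilon$.
\end{proof}

\begin{lemma}\label{lleaf}
Under the leaf measure \eqref{leaf}, $\langle\cos2\pi y_S\rangle\ge e^{-600\nu}$.
\end{lemma}

\begin{proof}
Write $y=y_S$ and $\nabla=\nabla_S$, and let $\|\cdot\|_2$ be the $L^2$ norm in space and time. Remove the common shift by requiring one fixed path to start at zero. This gives a path system. We first show that, for deterministic continuous $\alpha$ and $\gamma$,
\begin{equation}\label{var}
\Big\langle\Big(\int\alpha\cdot\nabla h\,dt\Big)^2\Big\rangle\le\frac4a\|\alpha\|_2^2,
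\qquad
\Big\langle\Big(\int\gamma(t)\cdot h(dt)\Big)^2\Big\rangle\le\lambda\|\gamma\|_2^2 .
\end{equation}
The second integral is the signed sum of $\gamma$ over the jumps.

For the first bound, treat $\alpha$ as a source in $Q=\frac a4\|\nabla h+\alpha\|_2^2$. As in Lemma~\ref{basic}, $Z$ is bounded, so $Z(\alpha)\le Z(0)$. This says that $\langle\cosh(\frac a4\int\alpha\cdot\nabla h)\rangle\le e^{a\|\alpha\|_2^2/8}$. Scaling $\alpha$ to zero proves the bound.

For the second, start from independent paths that begin at zero and jump up and down at rate $\kappa$ each. For these paths the variance equals $\lambda\|\gamma\|_2^2$. The law of $h-h(0)$ under the leaf measure is obtained by reweighting them with
\[
G(w)=\sum_k\exp\{-a\|\nabla(k+w)\|_2^2/8\},
\]
where $k$ runs over the lattice of allowed initial values. This function is positive definite, since it is the limit of $|I|^{-1}\sum_{k,k'\in I}\exp\{-a\|\nabla(k-k'+w)\|_2^2/8\}$ over growing cubes $I$. Lemma~\ref{rep}(d) now gives the bound.

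Let $\mathcal L=\nabla^\top\nabla$, let $\Pi$ project onto functions of mean zero, and put $v=\sqrt{a\lambda}$. For $o\in S$ take
\[
\gamma(t)=(1-t/b)\,e^{-vt\sqrt{\mathcal L}}\delta_o,\qquad \alpha=\nabla\mathcal L^{-1}\Pi\gamma' .
\]
We have $\gamma(0)=\delta_o$ and $\gamma(b)=0$, and the constant component of $\gamma'$ is $-1/(br^2)$. Integration by parts gives
\[
y-h_o(0)=\int\gamma(t)\cdot h(dt)+\int\alpha\cdot\nabla h\,dt .
\]
The eigenvalues $\mu_k$ of $\sqrt{\mathcal L}$, indexed by $k\in\{0,\dots,r-1\}^2$, satisfy $\mu_k\ge2|k|/r$. Hence
\[
\frac1{r^2}\sum_{k\ne0}\frac1{\mu_k}\le\frac1{2r}\sum_{j=1}^{r-1}\frac{2j+1}j\le\frac32 .
\]
If $r\ge2$ then $r\le2vb$, so $1/b\le v\mu_k$ for all $k\neq0$. Also $b/r^2\le1/v$. Averaging over $o$ gives
\begin{align*}
\frac1{r^2}\sum_o\|\gamma\|_2^2&\le\frac1{r^2}\Big(b+\sum_{k\ne0}\frac1{2v\mu_k}\Big)\le\frac7{4v},\\
\frac1{r^2}\sum_o\|\alpha\|_2^2&\le\frac1{r^2}\sum_{k\ne0}\frac{(1/b+v\mu_k)^2}{2v\mu_k^3}\le3v .
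\end{align*}
By \eqref{var}, some $o$ has $\langle(y-h_o(0))^2\rangle\le7\lambda/(2v)+24v/a\le28\nu$. Since $h_o(0)$ is an integer, Lemma~\ref{rep}(c) gives $\langle\cos2\pi y\rangle\ge e^{-56\pi^2\nu}\ge e^{-600\nu}$.
\end{proof}

\begin{lemma}\label{tree}
The root weight $f$ in \eqref{root} belongs to $\mathcal C(500)$.
\end{lemma}

\begin{proof}
Use the variable $x=2\pi\psi$. Up to a constant factor, integrating over a child with stiffness $K_S$ applies the heat operator $e^{t\,d^2/dx^2}$ to its weight, with $t=2\pi^2/K_S$. Call the result the child's message. The weight of a parent is the product of its two equal messages. Squaring maps $\mathcal C(J)$ into $\mathcal C(2J)$.

The message of a leaf is
\[
u(x)=1+2\sum_{k\ge1}\zeta^{k^2}\phi_k\cos kx,\qquad\phi_k=\langle\cos2\pi ky\rangle .
\]
Lemma~\ref{lleaf} gives $\phi_1\ge4\zeta$. Since $\zeta\le1/4$, we have $u\le2$ and $\sum_{k\ge2}k^2\zeta^{k^2}\le\zeta^2$. Using $|\sin kx|\le k\sin x$ on $[0,\pi]$, we get $-u'\ge6\zeta^2\sin x$. Thus $u\in\mathcal C(3\zeta^2)$, and the weights of level one lie in $\mathcal C(J_1)$ with $J_1=6\zeta^2$.

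Next, let $u(t,x)$ solve $u_t=u_{xx}$ with $u(0,\cdot)\in\mathcal C(J(0))$. Let $J'=-J-2J^2$, that is,
\[
1/J(t)=e^t\{1/J(0)+2\}-2 .
\]
The function $w=-u_x-J(t)u\sin x$ vanishes at $x=0,\pi$ and is nonnegative at $t=0$. Direct differentiation gives
\[
w_t-w_{xx}+2Jw\cos x=2J^2(1-\cos x)\,u\sin x\ge0\qquad\text{on }[0,\pi].
\]
The parabolic maximum principle gives $w\ge0$, so $u(t,\cdot)\in\mathcal C(J(t))$.

On the remaining tree edges $t=2\pi^2/10^5$. The weights of level $j$ therefore lie in $\mathcal C(J_j)$, where
\[
\frac1{J_{j+1}}=\frac{e^t}{2J_j}+e^t-1\le\frac2{3J_j}+2\cdot10^{-4}.
\]
By \eqref{par}, $1/J_D\le(2/3)^{D-1}/(6\zeta^2)+6\cdot10^{-4}\le1/500$.
\end{proof}

\begin{lemma}\label{peierls}
For the coarse flow $m$ with $\dv m=\rho$, we have $\mathcal Z(m)\le e^{-\|\rho\|/\ell}\mathcal Z(0)$.
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the probability measure defined by \eqref{root} with $m=0$. Call a cell $X$ bad if $\Psi_X$ is at distance more than $1/8$ from $\Z$. By Lemma~\ref{tree}, $f$ decreases on $[0,\pi]$ and
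\[
f(\pi/4)\le e^{-500(\cos\frac\pi8-\cos\frac\pi4)}f(\pi/8)\le e^{-100}f(\pi/8).
\]
Given the other roots, $\Psi_X$ modulo one has density proportional to $f(2\pi\psi)\sum_{j\in\Z}e^{-40(\psi+j-w)^2}$ for some $w$. The maximum of this Gaussian sum is attained at $\psi=w$, by Poisson summation. Its minimum is at least $e^{-10}$ times the maximum, by pairing $j$ with $-j$. So the conditional probability that $X$ is bad is at most $8e^{10}e^{-100}\le e^{-80}$. For any set $\mathcal S$ of cells, it follows that
\begin{equation}\label{bad}
\mathbb E\exp\big(80\,\#\{\text{bad cells in }\mathcal S\}\big)\le2^{|\mathcal S|}.
\end{equation}

Separate $\Psi$ into integer parts and fractional parts $\xi_X\in[-\frac12,\frac12)$. Then
\[
\mathcal Z(m)=\sum_{k:\ \dv k=\rho}\int e^{-10|k+\partial\xi|^2}\prod_Xf(2\pi\xi_X)\,d\xi,
\]
where $k$ runs over integer coarse flows. For each $k$, fix a decomposition into directed cycles and paths that all follow the direction of $k$. There is one path, of length at least one, for each unit of positive charge. Write $k=k^\circ+\gamma$, where $\gamma$ is the sum of the paths and $\dv k^\circ=0$. The total length of the paths is $L=\sum_e|\gamma_e|$. Lifting $\gamma$ to the fine lattice shows that $L\ge\|\rho\|/\ell$.

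Consider an edge with $j=|\gamma_e|\ge1$, and put $d=(\partial\xi)_e$. Since $k^\circ_e\gamma_e\ge0$,
\[
(k_e+d)^2-(k_e^\circ+d)^2\ge j^2-2j|d| .
\]
If neither adjacent cell is bad, then $|d|\le1/4$ and this is at least $j/2$. In all cases $|d|\le1$, so it is at least $j/2-2$. Let $\mathcal S$ be the set of cells adjacent to the paths, so that $|\mathcal S|\le2L$. A cell has four sides, and therefore
\[
e^{-10|k+\partial\xi|^2}\le e^{-10|k^\circ+\partial\xi|^2}
\exp\big(-5L+80\,\#\{\text{bad cells in }\mathcal S\}\big).
\]
The paths and $k^\circ$ determine $k$. We sum over $k^\circ$, integrate over $\xi$, and use \eqref{bad}. There are at most $4^j$ paths of length $j$ from a given vertex, so
\[
\frac{\mathcal Z(m)}{\mathcal Z(0)}\le\sum_{\text{path families}}(4e^{-5})^L
\le e^{-\|\rho\|/\ell}\prod_{\text{positive unit charges}}\ \sum_{j\ge1}(16e^{-4})^j .
\]
Each of the last sums is less than one.
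\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
It suffices to treat finite $\beta$, since the bound does not depend on $\beta$. By Lemma~\ref{basic} we may enlarge $\Lambda$ so that it is tiled by cells with corners in $\ell\Z^2$.

Suppose first that $\rho\ne0$ is supported on corners. Regard the restrictions of $h$ to the slabs as separate paths. The integrand of \eqref{Z} at the source $s\eta$ is $\kappa^{\#h}Ge^{-Q_*/2}$, where
\[
G(h,s)=\mathbb I\{\text{the paths match cyclically in time}\}
\exp\Big\{-\frac12\Big(a\int_0^\beta|s\eta+\partial h|^2dt-Q_*(h,s)\Big)\Big\}.
\]
By Lemma~\ref{dom}, $G$ is positive definite. Lemmas~\ref{rep}(a) and~\ref{peierls} give
\[
\frac{Z(\eta)}{Z(0)}\le\Big(\frac{\mathcal Z(m)}{\mathcal Z(0)}\Big)^n\le e^{-n\|\rho\|/\ell}.
\]
Since $n/\beta=1/b\ge a/(2K)$,
\begin{equation}\label{corner}
V_\beta(\rho)\ge\frac a{2K\ell}\|\rho\| .
\end{equation}
This also holds for $\rho=0$.

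For general $\rho$, move the charge at each $x$ along a shortest path to $\ell\lfloor x/\ell\rfloor$. This produces charges $\tilde\rho$ on the corners and an integer flow $\eta'$ with $\dv\eta'=\tilde\rho-\rho$. Each path has length at most $2\ell$, and each edge is used by at most $\ell^2$ paths. As $\rho$ is integer valued,
\[
\sum_e|\eta_e'|\le2\ell|\rho|^2,\qquad|\eta'|^2\le2\ell^3|\rho|^2 .
\]
Lemma~\ref{basic} gives $a|\rho|^2\le16V_\beta(\rho)$ and
\[
V_\beta(\tilde\rho)\le2V_\beta(\rho)+a|\eta'|^2\le34\ell^3V_\beta(\rho).
\]
Applying \eqref{corner} to $\tilde\rho$, we conclude that
\[
\|\rho\|\le\|\tilde\rho\|+2\ell|\rho|^2\le\frac{68K\ell^4+32\ell}aV_\beta(\rho).
\]
The theorem follows from $\ell\le Ce^{C\nu}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
Only the upper bounds remain.

\emph{Temperature.} Lemma~\ref{rep}(a), with $z=0$ and $G=1$, gives
\[
e^{-\beta V_\beta(\delta_x-\delta_y)}\ge
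\frac{\sum_{\dv k=\delta_x-\delta_y}e^{-\beta a|k|^2/2}}{\sum_{\dv k=0}e^{-\beta a|k|^2/2}} .
\]
By Fourier expansion, the right side is the two-point function $\langle\cos(\vartheta_x-\vartheta_y)\rangle$ of the Villain spin model on $\Lambda$, with free boundary and inverse temperature $1/(\beta a)$. We use the following theorem \cite{FS}; see also \cite{AHPS}. There is $\beta_0<\infty$ such that, at every inverse temperature at least $\beta_0$, the infinite-volume two-point function of the Villain model on $\Z^2$ is bounded below by a constant times a negative power of $1+|x-y|$. Hence the potential grows at most logarithmically when $1/\beta\ge\beta_0a$, and $T_c\le\beta_0a$.

\emph{Tension.} Lemma~\ref{basic} gives $\sigma(\infty)\le a/2$, so we may assume $\nu\ge1$. Let $\Omega>0$ be the normalized ground state of $H$ on the whole space, and let $e_0$ be its energy. It is unique, hence gauge invariant. Now let $\langle\cdot\rangle$ denote expectation under $\Omega^2$. For smooth $\Phi$,
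\begin{equation}\label{gs}
(\Phi\Omega,(H-e_0)\Phi\Omega)=\frac a2\langle|\nabla_\theta\Phi|^2\rangle .
\end{equation}

We first bound large magnetic fields by an Agmon-type estimate. Let $\Omega'$ and $e'$ be the ground state and energy of $H'=H-\lambda(1-\cos B_p)$. Since $\partial^\top$ is onto, there are translations of $\theta$ that shift $B_p$ by any amount and fix every other $B_q$. These commute with $H'$, so $B_p$ is uniform under $\Omega'^2$. Take the trial state $\chi(B_p)\Omega'$, where $\chi$ is a normalized bump of width $\nu^{-1/2}$. Identity \eqref{gs} for $H'$ gives $e_0\le e'+C(a\nu+\lambda/\nu)$. With $W=\nu(1-\cos B_p)$, it follows that
\[
H-e_0\ge\sqrt{a\lambda}\,(W-C).
\]
For $\Phi=e^{W/4}$ we have $\frac a2|\nabla_\theta\Phi|^2=\frac\lambda8\Phi^2\sin^2B_p\le\frac14\sqrt{a\lambda}\,W\Phi^2$. So \eqref{gs} implies $\langle e^{W/2}(W-C_1)\rangle\le0$ for an absolute constant $C_1$. Thus $\langle e^{W/2}\rangle\le\langle e^{W/2}(C_1+1-W)\rangle\le C$, and
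\begin{equation}\label{tail}
\langle\mathbb I\{\cos B_p\le0\}\rangle\le Ce^{-\nu/2}.
\end{equation}

Let $\eta$ be the unit flow along the segment from $(0,0)$ to $(R,0)$, and put $w=\lceil e^{\nu/4}\rceil$. Define $\tau_p=1-j/w$ on the $j$th row of $R$ plaquettes above the segment, for $0\le j<w$, and $\tau_p=0$ elsewhere. For large $\Lambda$,
\[
|\eta-\partial\tau|^2\le R/w+2w,\qquad|\tau|^2\le Rw .
\]
Fix a smooth real $2\pi$-periodic function $\varphi$ with $\varphi(x)=x$ on $[-\pi/2,\pi/2]$, and set
\[
\Phi=\exp\Big\{i\eta\cdot\theta-i\sum_p\tau_p\varphi(B_p)\Big\}.
\]
Then $\Phi\Omega$ is a unit vector with charges $\dv\eta$, and
\[
|\nabla_\theta\Phi|=\big|\eta-\partial\tau+\partial\big(\tau(1-\varphi'(B))\big)\big| .
\]
The operator norm of $\partial$ is at most $\sqrt8$. By \eqref{gs} and \eqref{tail},
\[
V_\infty(\dv\eta)\le a\big(R/w+2w+CRwe^{-\nu/2}\big).
\]
Dividing by $R$ and letting $R\to\infty$ gives $\sigma(\infty)\le Cae^{-\nu/4}$.
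\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
We condition on the non-abelian part of the field, as in \cite{Fro}. Pull back along the covering $U(1)\times SU(N)\to U(N)$ given by $(e^{i\theta},W)\mapsto e^{i\theta}W$. The Hamiltonian becomes
\[
\frac a{2N}\sum_eE_e^2-\frac a2\sum_e\Delta_e^{SU(N)}
+\lambda\sum_p\big\{N-\operatorname{Re}(e^{iB_p}\tr W_p)\big\},
\]
restricted to functions invariant under the kernel of the covering. The projection onto these functions is an average over $k\in\{0,\dots,N-1\}^\cE$. Its $k$th term is $e^{2\pi ik\cdot E/N}$ times the translation $W_e\mapsto e^{-2\pi ik_e/N}W_e$.

Insert this projection in the trace, and lift the gauge transformations to the covering group. Integration over their $U(1)$ components imposes $\dv E=\rho$, up to an irrelevant overall sign. Apply the Feynman--Kac formula to the $SU(N)$ variables and the Dyson series to the $U(1)$ variables. With $\dv\eta=\rho$, this gives
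\[
Z_N(\pi)=\int\prod_x\overline{\chi_x(\gamma_x)}\ Z'_{k,W}(\eta)\ \mu(d\gamma,dk,dW).
\]
Here $\gamma\in SU(N)^\Lambda$, and $\mu$ is a finite positive measure that does not depend on $\pi$. Up to a constant factor, it consists of Haar measure for $\gamma$ and $W(0)$, uniform measure for $k$, and the unnormalized Brownian bridge from $W(0)$ to its transform under $(\gamma,k)$.

The quantity $Z'_{k,W}$ has the form in Definition~\ref{d1}. Its quadratic form is that of \eqref{Z} with $a/N$ in place of $a$, and
\[
z_p(t)=\frac\lambda2\tr W_p(t),\qquad G(h,s)=e^{2\pi ik\cdot(s+\partial h(0))/N}.
\]
The function $G$ is a character, and $|z_p(t)|\le N\lambda/2$. Lemma~\ref{rep}(a) gives
\[
|Z'_{k,W}(\eta)|\le Z'_{k,W}(0)\,e^{-\beta\widetilde V_\beta(\rho)},
\]
where $\widetilde V_\beta$ is the free energy for \eqref{H} with couplings $(a/N,N\lambda)$. Now $|\chi_x|\le\dim\pi_x$ and $\int Z'_{k,W}(0)\,d\mu=Z_N(\mathbf 1)$. Theorem~\ref{t1}, applied to $\widetilde V_\beta$, completes the proof.
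\end{proof}

\end{document}
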